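\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\scS}{\mathcal S}
\newcommand{\Lie}{\mathcal L}
\newcommand{\Ro}{\mathring R}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{Einstein metrics on surface bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension at least five, we construct closed Einstein manifolds of negative scalar curvature which have no finite cover homotopy equivalent to a K\"ahler manifold, to a nonpositively curved manifold, or to a product. They are surface bundles with pseudo-Anosov monodromy over cyclic covers of hyperbolic manifolds.

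The method comes from the work of Dervan and Sektnan on extremal K\"ahler metrics. The hyperbolic metrics on the fibres are not unique, and we choose among them by projecting the first error term of the Einstein equation to the bundle of their infinitesimal deformations. The resulting equation is solved by a closed Weil--Petersson geodesic, and we correct this solution to an Einstein metric.
\end{abstract}

\maketitle

\section{Introduction}

A non-isotrivial holomorphic family of compact Riemann surfaces over a compact curve has a total space with ample canonical bundle. By the theorem of Aubin and Yau \cite{aubin,yau}, this surface bundle carries a solution of
\begin{equation}\label{einstein}
\Ric(g)=-g.
\end{equation}
Its monodromy is infinite, so the metric is not a quotient of a product. The argument uses in an essential way that the classifying map to the moduli space of curves is holomorphic, and it says nothing about surface bundles with no complex structure. In this paper we solve \eqref{einstein} on a large class of such bundles.

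Our motivation is the long-standing shortage of closed solutions of \eqref{einstein}, discussed in \cite{besse} and in the introduction of \cite{FP}. Up to products and finite covers, the published examples known to us are of four kinds: locally symmetric spaces, K\"ahler--Einstein manifolds, the Dehn fillings of Anderson and Bamler \cite{anderson,bamler}, and the branched covers of Fine--Premoselli and Hamenst\"adt--J\"ackel \cite{FP,HJ}. (The recent four-dimensional examples of Ozuch \cite{ozuch} have positive scalar curvature.) Every manifold in this list either is K\"ahler or admits a metric of nonpositive sectional curvature. We formulate the problem of going beyond these two sources as follows.

\begin{question}\label{question}
Is there a closed Einstein manifold of negative scalar curvature with no finite cover homotopy equivalent to a product of closed K\"ahler manifolds and closed nonpositively curved manifolds?
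\end{question}

\noindent Products with a single factor are included. In dimensions two and three the answer is no, since Einstein metrics have constant curvature. We show that it is yes in every dimension at least five.

\subsection{Harmonic families}

Our starting point is an idea of Dervan and Sektnan \cite{DS}, who construct extremal K\"ahler metrics on holomorphic submersions, extending work of Hong and Fine \cite{hong,fine}. Their fibres have canonical metrics, but these are not unique, and the fibrewise linearised operators have kernels which form a vector bundle over the base. They require the subleading term of the scalar curvature to have no component in this bundle. This is their optimal symplectic connection equation. Its linearisation is elliptic, and it is the operator which removes the same component from all later error terms.

We apply this idea to \eqref{einstein}. Let $\Sigma$ be a closed oriented surface of genus at least two, and consider a $\Sigma$-bundle over an Einstein manifold $B$. The canonical metrics on the fibres are the hyperbolic ones. They are parametrised by Teichm\"uller space $\T$, and the fibrewise kernel is the tangent space of $\T$. For the families we use, the component of the Ricci tensor in this kernel is a multiple of the tension field of the classifying map, for the Weil--Petersson metric. The equation which selects the fibre metrics therefore asks that the classifying map be \emph{harmonic}. Harmonic maps to moduli spaces are familiar from Kaluza--Klein theory, and appear for flat fibres in Lott's work on the Ricci flow \cite{lott}.

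The small parameter in \cite{DS} is the size of the fibres, which \eqref{einstein} does not allow us to vary. Instead we make the base long. A surjection $\pi_1(B)\to\Z$ is induced by a map $B\to S^1$, and this map has an $N$-th root $B_N\to S^1$ on the associated $N$-fold cyclic cover $B_N$. Given a diffeomorphism $\phi$ of $\Sigma$, let
$$M_N\longrightarrow B_N$$
be the pullback of the mapping torus of $\phi$ by this root. The fibres of $M_N$ need only change shape at speed $1/N$.

\subsection{Einstein metrics on surface bundles}

We first state the result in its simplest case, which is five-dimensional.

\begin{theorem}\label{thm:five}
Let $\phi$ and $\psi$ be diffeomorphisms of closed oriented surfaces $\Sigma$ and $\Sigma'$ of genus at least two, representing pseudo-Anosov mapping classes. Then for all $N\gg0$ the mapping torus of $\phi\times\psi^N$ admits an Einstein metric of negative scalar curvature.
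\end{theorem}

\noindent With one surface in place of two, the corresponding statement is Thurston's hyperbolisation theorem for fibred three-manifolds \cite{otal}, which supplies the base in our construction. The general result allows any negatively curved Einstein base of dimension at least three. We write $\ell$ for the Weil--Petersson translation length of $\phi$, normalised as in Section \ref{sec:teich}.

\begin{theorem}\label{thm:main}
Let $(B,g_B)$ be a closed connected manifold of dimension $n\geq3$ with negative sectional curvature and $\Ric(g_B)=-g_B$. Let $\alpha$ be a harmonic one-form on $B$ whose periods define a surjection $\pi_1(B)\to\Z$, and let $\phi$ be pseudo-Anosov. Then for all $N\gg0$ the manifold $M_N$ admits a metric $g_N$ with $\Ric(g_N)=-g_N$. Its volume is
\begin{equation}\label{volume}
\Vol(M_N,g_N)=2\pi|\chi(\Sigma)|\Vol(B)\,N+\frac{\ell^2\,\|\alpha\|^2_{L^2(B)}}{8N}+O(N^{-2}).
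\end{equation}
\end{theorem}

\noindent Closed hyperbolic manifolds with $b_1>0$ exist in every dimension by Millson \cite{millson}, and every closed hyperbolic three-manifold has such a finite cover by Agol \cite{agol}. Formula \eqref{volume} may be compared with Brock's theorem that, for fixed $\Sigma$, the hyperbolic volume of the mapping torus of $\phi$ is comparable to $\ell$ \cite{brock}. Taking $B$ hyperbolic answers Question \ref{question}.

\begin{theorem}\label{thm:new}
For each $d\geq5$ there are closed $d$-manifolds, of infinitely many homotopy types, with the following properties.
\begin{enumerate}[(i)]
\item They admit Einstein metrics with negative scalar curvature and restricted holonomy $SO(d)$.
\item None of their finite covers is homotopy equivalent to a closed K\"ahler manifold, to a closed manifold of nonpositive sectional curvature, or to a product of closed manifolds of positive dimension.
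\end{enumerate}
\end{theorem}

We do not answer Question \ref{question} in dimension four. Our construction is obstructed when the base is a surface, for the reason given in Remark \ref{rem:four}.

The proof follows the scheme of \cite{fine,DS}. We solve the equation to arbitrarily high order in $1/N$, bound the inverse of the linearisation by a power of $N$, and apply the contraction mapping theorem. Since the base does not become flat in our limit, the expansions are two-scale expansions of the kind used in periodic homogenisation \cite{BLP}. The role of the linearised optimal symplectic connection operator is taken by the Jacobi operator of a closed Weil--Petersson geodesic. This has a one-dimensional kernel, given by sliding along the geodesic, which does not come from a continuous symmetry. We therefore first solve the equation up to one real parameter. We then remove the parameter by finding a critical point of the Einstein--Hilbert action on a circle of metrics, a standard device in variational perturbation theory \cite{AM}.

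\vspace{4mm}\noindent{\bf Outline:} Section \ref{sec:prelim} collects what we need about the Einstein operator and Teichm\"uller space. In Section \ref{sec:families} we compute the curvature of a slowly varying family of hyperbolic metrics and study the topology of $M_N$. The approximate solutions are built in Section \ref{sec:approx}. Section \ref{sec:solve} contains the uniform linear estimate and the proofs of the theorems.

\vspace{4mm}\noindent{\bf Notation:} We fix $\Sigma,\phi,B,\alpha$ as in Theorem \ref{thm:main}, with $\phi$ orientation preserving. We put $d=n+2$, and write $a>0$ for the mean value of $|\alpha|^2$ on $B$. The map $\phi\times\mathrm{id}$ of a product is again denoted $\phi$. A symmetric two-tensor on $\Sigma\times B$ is the sum of a vertical, a mixed and a horizontal block, the vertical directions being those of $\Sigma$. The letter $C$ denotes positive constants independent of $N$ and of the phase $t\in[0,1]$ introduced in Section \ref{sec:twoscale}.

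\section{Preliminaries}\label{sec:prelim}

\subsection{The Einstein operator}

For a metric $g$ set $E(g)=\Ric(g)+g$. Let $\delta_g=-\dv_g$ on symmetric two-tensors. Its adjoint is $\delta_g^*Z=\frac12\Lie_{Z^\sharp}g$, and the Bianchi operator is $\beta_g=\delta_g+\frac12d\tr_g$. Let $\Ro$ be the action of the curvature on symmetric two-tensors, with the sign for which $\Ro g=\Ric(g)$. Define a self-adjoint elliptic operator $L_g$ by
\begin{equation}\label{defL}
2L_gh=\nabla^*\nabla h-2\Ro h+E(g)\circ h+h\circ E(g).
\end{equation}
We use the standard identities \cite{besse,biquard}
\begin{equation}\label{identities}
DE_g=L_g-\delta_g^*\beta_g,\qquad \beta_gE(g)=0,\qquad 2\beta_g\delta_g^*=\nabla^*\nabla-\Ric(g).
\end{equation}
Naturality of $E$ gives $DE_g(\delta_g^*Z)=\frac12\Lie_{Z^\sharp}E(g)$. On a closed manifold, the Einstein--Hilbert action with cosmological term and its first variation are
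\begin{equation}\label{action}
\scS(g)=\int(\tr_gE(g)-2)\,dv_g,\qquad
D\scS_g(h)=-\int\big\langle E(g)-\tfrac12(\tr_gE(g))g,\,h\big\rangle\,dv_g.
\end{equation}

The following Bochner formula is due to Koiso \cite{koiso}; see also \cite[Chapter 12]{besse}.

\begin{lemma}\label{lem:koiso}
Suppose $\Ric(g)=-g$. Let $h$ be a symmetric two-tensor with eigenvalues $\lambda_i$, and let $K_{ij}$ be the sectional curvatures of an orthonormal eigenbasis. Then
\begin{equation}\label{koiso}
|\nabla h|^2-2\langle\Ro h,h\rangle=|d^\nabla h|^2+|\delta h|^2-\sum_{i<j}K_{ij}(\lambda_i+\lambda_j)^2+\dv Y,
\end{equation}
where $|d^\nabla h|^2=\frac12\sum(\nabla_ih_{jk}-\nabla_jh_{ik})^2$ and the vector field $Y$ is a contraction of $h\otimes\nabla h$.
\end{lemma}

\begin{proof}
Commuting derivatives gives $|\nabla h|^2=|d^\nabla h|^2+|\delta h|^2+|h|^2+\langle\Ro h,h\rangle+\dv Y$. We have $\langle\Ro h,h\rangle=2\sum_{i<j}K_{ij}\lambda_i\lambda_j$, and $|h|^2=-\sum_{i<j}K_{ij}(\lambda_i^2+\lambda_j^2)$ by the Einstein condition. The formula follows.
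\end{proof}

On $B$ the curvature term in \eqref{koiso} is positive definite: as $n\geq3$, the sums $\lambda_i+\lambda_j$ vanish simultaneously only if $h=0$. For a hyperbolic metric $g$ on $\Sigma$ it equals $(\tr h)^2$. Hence $L_g\geq0$ on $\Sigma$, with kernel
$$Q(g)=\{h:\ \tr_gh=0,\ \delta_gh=0\},$$
the space of real parts of holomorphic quadratic differentials.

\begin{lemma}\label{lem:product}
Let $g$ be hyperbolic, and let $L,\beta,DE$ be the operators of the product metric $g+g_B$ on $\Sigma\times B$. Let $\Pi$ be the $L^2$-projection onto the pullback of $Q(g)$.
\begin{enumerate}[(i)]
\item We have $\ker L=Q(g)$ and $\Pi\circ DE=0$.
\item If $\Pi f=0$ and $\beta f=0$, then $DE(L^{-1}f)=f$, where $L^{-1}$ is the inverse on $Q(g)^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $\int|\nabla h|^2-2\langle\Ro h,h\rangle$ is the sum of its values on the three blocks of $h$. On the horizontal block it is positive, by Lemma \ref{lem:koiso} for $B$. On the mixed block $\Ro$ vanishes, and the form is positive because $\Sigma$ has no non-zero parallel one-form. On the vertical block it is non-negative, and it vanishes exactly when $h$ lies in $Q(g)$ on each fibre and is constant along $B$. This identifies $\ker L$. Elements of $Q(g)$ are divergence free, so $\Pi\delta^*=0$, and hence $\Pi\circ DE=0$.

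Linearising the Bianchi identity gives $\beta L=\beta\delta^*\beta$, and $\beta\delta^*=\frac12(\nabla^*\nabla+1)$ is invertible. Thus $\beta f=0$ implies $\beta L^{-1}f=0$, and (ii) follows from \eqref{identities}.
\end{proof}

\subsection{Teichm\"uller space}\label{sec:teich}

We regard $\T$ as the space of hyperbolic metrics on $\Sigma$ modulo diffeomorphisms isotopic to the identity, and refer to \cite{tromba} for the facts in this paragraph. The velocity of a smooth path $g_s$ of hyperbolic metrics decomposes uniquely and smoothly as
\begin{equation}\label{velocity}
\dot g_s=q_s+\Lie_{X_s}g_s,\qquad q_s\in Q(g_s).
\end{equation}
This identifies $T_{[g]}\T$ with $Q(g)$. We normalise the Weil--Petersson metric by $\|q\|^2=\int_\Sigma|q|^2dv_g$. Call the path \emph{transverse} if $X_s=0$. In that case the covariant acceleration of $[g_s]$ in $\T$ is the $L^2$-projection of $\ddot g_s$ to $Q(g_s)$. In general, if $\rho_s$ is the flow of $-X_s$, then $\rho_s^*g_s$ is transverse.

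\begin{theorem}\label{thm:wp}
\begin{enumerate}[(i)]
\item \cite{tromba,wolpert} The Weil--Petersson metric has negative sectional curvature.
\item \cite{DW} A pseudo-Anosov mapping class preserves a complete Weil--Petersson geodesic in $\T$, and acts on it by a non-trivial translation.
\end{enumerate}
\end{theorem}

From now on $g_s$, for $s\in\R$, is a transverse lift of the geodesic preserved by $\phi$, parametrised so that $[g_{s+1}]=[\phi^*g_s]$. Changing $\phi$ by an isotopy, we arrange that $g_1=\phi^*g_0$. Uniqueness of transverse lifts then gives $g_{s+1}=\phi^*g_s$ for all $s$. We write $v_s=\dot g_s$, so that $\|v_s\|=\ell>0$.

Let $\Gamma(Q)$ be the space of smooth families $\zeta_s\in Q(g_s)$ with $\zeta_{s+1}=\phi^*\zeta_s$. These are the sections of a finite rank vector bundle over $\R/\Z$. The Jacobi operator
$$J\zeta=\nabla_s\nabla_s\zeta+R^{WP}(\zeta,v)v$$
acts on $\Gamma(Q)$, and is the linearisation of the covariant acceleration at the geodesic.

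\begin{lemma}\label{lem:jacobi}
The kernel of $J$ is $\R v$. Its image consists of the sections $L^2$-orthogonal to $v$.
\end{lemma}

\begin{proof}
If $J\zeta=0$, then integration by parts and Theorem \ref{thm:wp}(i) show that $\zeta$ is parallel and proportional to $v$. The second claim follows because $J$ is elliptic and self-adjoint.
\end{proof}

\section{Harmonic families}\label{sec:families}

\subsection{Two-scale tensors}\label{sec:twoscale}

Let $\hat B\to B$ be the infinite cyclic cover defined by $\alpha$. Write $\alpha=d\theta$ on $\hat B$, and let $\sigma$ be the deck transformation with $\theta\circ\sigma=\theta+1$. Then
$$B_N=\hat B/\langle\sigma^N\rangle,\qquad M_N=(\Sigma\times\hat B)/\langle\phi^{-1}\times\sigma^N\rangle.$$

\begin{definition}
A \emph{two-scale tensor} is a smooth family $h_s$, $s\in\R$, of tensor fields on $\Sigma\times B$ with $h_{s+1}=\phi^*h_s$. Given $\epsilon\in\R$ and a \emph{phase} $t\in\R$, set $u=\epsilon\theta+t$. The \emph{realisation} of $h$ is the tensor field on $\Sigma\times\hat B$ whose value at $(x,b)$ is $h_{u(b)}(x,b)$.
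\end{definition}

When $\epsilon=1/N$, realisations descend to $M_N$. So does the diffeomorphism $\phi$, and increasing $t$ by one pulls a realisation back by $\phi$. Differentiating a realisation in $t$ corresponds to differentiating $h$ in $s$.

In local coordinates $b^i$ on $B$, the derivative $\partial/\partial b^i$ of a realisation is the realisation of
$$\Big(\frac{\partial}{\partial b^i}+\epsilon\alpha_i\frac{\partial}{\partial s}\Big)h.$$
Natural differential operators such as $E$, $L$, $\beta$ and $\delta^*$ therefore act on two-scale tensors, with smooth dependence on $\epsilon$. At $\epsilon=0$ they are the usual operators on $\Sigma\times B$, with $s$ as a parameter. A two-scale tensor is determined by its realisations at all phases, so the identities \eqref{identities} continue to hold. We use the same symbol for a two-scale tensor and its realisation.

Our reference metric is
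$$\hat g=g_s+g_B.$$
We write $L_0,\beta_0,DE_0,\Pi$ for the operators of Lemma \ref{lem:product} for these product metrics. Their kernels $Q(g_s)$ have constant dimension, so $\Pi$ and $L_0^{-1}$ depend smoothly on $s$ and act on two-scale tensors.

For a smooth family of two-scale tensors, $O(\epsilon^m)$ means $\epsilon^m$ times another smooth family. On $M_N$ the realisation is then bounded by $CN^{-m}$, as is each of its covariant derivatives and $t$-derivatives. The manifolds $(M_N,\hat g)$ have volume proportional to $N$. They have uniformly bounded geometry, because the metrics $g_s$ form a compact family modulo $\phi$.

Finally, let $F$ be a continuous function on $(\R/\Z)\times B$. Over a point of $B$, the function $u:B_N\to\R/\Z$ takes $N$ equally spaced values. Hence
\begin{equation}\label{average}
\frac1N\int_{B_N}F(u(b),b)\longrightarrow\int_0^1\!\!\int_BF
\end{equation}
uniformly in $t$. For every $N$, the mean of the left side over $t\in[0,1]$ equals the right side. For two-scale tensors we put $(h,h')=\int_0^1\int_{\Sigma\times B}\langle h_s,h_s'\rangle\,dv\,ds$, computed with $g_s+g_B$.

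\subsection{The curvature of a family}

\begin{proposition}\label{prop:ricci}
Let $k_s$ be any transverse path of hyperbolic metrics on $\Sigma$, and let $u$ be any function on $\hat B$. Then
\begin{equation}\label{ricci}
E(k_u+g_B)=-\tfrac12(\tr\nabla du)\,\dot k-\tfrac12|du|^2\big(\ddot k-\tfrac12|\dot k|^2k\big)-\tfrac14|\dot k|^2\,du\otimes du.
\end{equation}
\end{proposition}

\begin{proof}
Use normal coordinates $b^i$ on the base, and put $A_i=\frac12k_u^{-1}\partial_ik_u$. With $x^\mu$ coordinates on $\Sigma$, the only Christoffel symbols besides those of the fibres and of the base are $\Gamma_{i\mu}^\nu=(A_i)_\mu^\nu$ and $\Gamma_{\mu\nu}^i=-g_B^{ij}(A_j)_{\mu\nu}$. The vertical block of the Ricci tensor (as an endomorphism), the mixed block and the horizontal block are then
\begin{gather*}
-\mathrm{Id}-\sum_i\big(\partial_iA_i+(\tr A_i)A_i\big),\qquad \dv_\Sigma A_i-d_\Sigma\tr A_i,\\
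-(g_B)_{ij}-\partial_i\tr A_j-\tr(A_iA_j);
\end{gather*}
compare \cite[Chapter 9]{besse}. Here $A_i=\frac12(\partial_iu)k^{-1}\dot k$ is trace free and divergence free. A trace-free symmetric tensor on a surface satisfies $\dot kk^{-1}\dot k=\frac12|\dot k|^2k$, so $k\,\partial_s(k^{-1}\dot k)=\ddot k-\frac12|\dot k|^2k$. Substituting gives \eqref{ricci}.
\end{proof}

Let $\gamma(s)=[k_s]$. On each fibre, the projection of \eqref{ricci} to $Q(k_u)$ is
$$-\tfrac12\big((\tr\nabla du)\,\dot\gamma+|du|^2\,\nabla_s\dot\gamma\big).$$
This is $-\frac12$ times the tension field of $\gamma\circ u:\hat B\to\T$. Its vanishing is our analogue of the optimal symplectic connection equation. It vanishes for $\hat g$, since $\theta$ is harmonic and $[g_s]$ is a geodesic.

\begin{remark}\label{rem:four}
If $B$ were a hyperbolic surface, the kernel of $L_0$ would also contain $Q(g_B)$. The trace-free part of $\alpha\otimes\alpha$ is a non-zero element of this space, so the last term of \eqref{ricci} could not be removed. This is why we assume $n\geq3$.
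\end{remark}

\subsection{The topology of the total space}

Obstructions to nonpositive curvature of the following kind go back at least to Kapovich and Leeb \cite{KL}.

\begin{proposition}\label{prop:top}
No finite cover of $M_N$ is homotopy equivalent to a closed manifold of nonpositive sectional curvature, or to a product of closed manifolds of positive dimension. If $B$ is real hyperbolic, none is homotopy equivalent to a closed K\"ahler manifold.
\end{proposition}

\begin{proof}
The manifold $M_N$ is aspherical, and $\pi_1(M_N)$ is an extension of $\pi_1(B_N)$ by $\pi_1(\Sigma)$. Let $\nu:\pi_1(M_N)\to\pi_1(B_N)\to\Z$ be the surjection with kernel $\pi_1(\Sigma)\times\pi_1(\hat B)$. Conjugation by $c\in\pi_1(M_N)$ acts on the conjugacy classes of $\pi_1(\Sigma)$ as $\phi^{\pm\nu(c)}$.

We use two classical facts. First, a non-zero power of a pseudo-Anosov class fixes no non-trivial conjugacy class \cite{thurston}. Second, by Preissmann's theorem, the centraliser of a non-trivial element of $\pi_1(B)$ is infinite cyclic, and $\pi_1(B)$ is not virtually abelian. In particular $\pi_1(\hat B)$ is infinite. Let $\Gamma\subset\pi_1(M_N)$ have finite index.

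Suppose $\Gamma$ is the fundamental group of a closed nonpositively curved manifold with universal cover $X$. Choose non-trivial elements $x\in\Gamma\cap\pi_1(\Sigma)$ and $y\in\Gamma\cap\pi_1(\hat B)$, and $z\in\Gamma$ with $\nu(z)\neq0$. The elements $x_j=z^jxz^{-j}$ have equal translation lengths on $X$, and they commute with $y$. So for each $j$ there is a point of $X$ at which both $x_j$ and $y$ attain their minimal displacement \cite[II.6.2]{BH}. After conjugating the pair $(x_j,y)$ in $\Gamma$, we may take this point in a fixed compact set. By properness, the pairs $(x_j,y)$ lie in finitely many conjugacy classes.

Hence there are $i\neq j$ and $c\in\Gamma$ such that $cyc^{-1}=y$ and $cx_ic^{-1}=x_j$. The images of $c$ and $y$ in $\pi_1(B_N)$ lie in one cyclic group, and $\nu(y)=0$, so $\nu(c)=0$. Thus $x_i$ and $x_j$ are conjugate in $\pi_1(\Sigma)$, contradicting the first fact.

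A product decomposition would give $\Gamma=\Gamma_1\times\Gamma_2$ with both factors infinite. If both had non-trivial image in $\pi_1(B)$, these images would be cyclic and $\pi_1(B)$ would be virtually abelian. So we may assume $\Gamma_1\subset\pi_1(\Sigma)$. Then $\Gamma_2$ contains an element with $\nu\neq0$ which centralises $\Gamma_1$, again contradicting the first fact.

For the last statement we may pass to covers and assume that the base is oriented. The pullback of its top cohomology class is non-zero in every finite cover of the total space, since its product with the vertical Euler class is non-zero. But by Sampson's theorem \cite{sampson}, a continuous map from a closed K\"ahler manifold to a closed real hyperbolic manifold is zero on real cohomology in degrees greater than two.
\end{proof}

\section{The approximate Einstein metrics}\label{sec:approx}

We now improve $\hat g$ to a solution of any prescribed order. Errors in $\Gamma(Q)$ are removed by moving the path in $\T$, and the remaining errors by applying $L_0^{-1}$. As in \cite{DS}, these two corrections enter at different orders in the small parameter.

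\subsection{Moving the path}

For small $\xi\in\Gamma(Q)$, let $g_s^\xi$ be the hyperbolic metric conformal to $g_s+\xi_s$. The derivative of $\xi\mapsto g^\xi$ at zero is the identity, because elements of $Q(g_s)$ preserve the curvature to first order. Let $X^\xi_s$ be the vector field in the decomposition \eqref{velocity} of the velocity of $g_s^\xi$, so that $X^0=0$. Let $A(\xi)_s\in Q(g^\xi_s)$ be the covariant acceleration of $[g_s^\xi]$, and let $\Pi^\xi$ be the projection of Lemma \ref{lem:product} for $g^\xi_s+g_B$.

Define a two-scale metric $G(\epsilon,\xi)$ by giving $(U,W)\in T\Sigma\oplus TB$ the squared length
\begin{equation}\label{defG}
\big|U+\epsilon\,\alpha(W)X_s^\xi\big|^2_{g_s^\xi}+|W|^2_{g_B}.
\end{equation}
Below, $\xi$ and the other arguments vary only in finite-dimensional smooth families. All of these objects then depend smoothly on the parameters.

\begin{lemma}\label{lem:psi}
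For every symmetric two-scale tensor $H$ we have
$$E\big(G(\epsilon,\xi)+\epsilon^2H\big)=\epsilon^2\,\Psi(\epsilon,\xi,H),$$
where $\Psi$ is smooth near $\epsilon=0$ and
\begin{equation}\label{psi}
\Psi(0,\xi,H)=\Psi(0,\xi,0)+DE_{g^\xi_s+g_B}H,\qquad \Pi^\xi\Psi(0,\xi,H)=-\tfrac a2A(\xi).
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho_s$ be the flow of $-X^\xi_s$, so that $k_s=\rho_s^*g_s^\xi$ is transverse. The diffeomorphism $(x,b)\mapsto(\rho_{u(b)}(x),b)$ of $\Sigma\times\hat B$ has differential
$$(U,W)\mapsto\big(d\rho_u(U)-\epsilon\alpha(W)X^\xi_u,\ W\big).$$
It therefore pulls the realisation of $G(\epsilon,\xi)$ back to $k_u+g_B$. Since $du=\epsilon\alpha$ is coclosed, Proposition \ref{prop:ricci} gives
$$E(G(\epsilon,\xi))=-\epsilon^2(\rho_s)_*\Big(\tfrac12|\alpha|^2\big(\ddot k-\tfrac12|\dot k|^2k\big)+\tfrac14|\dot k|^2\alpha\otimes\alpha\Big)+O(\epsilon^3).$$
The projection $\Pi^\xi$ averages the vertical block over $B$ and projects the result to $Q(g_s^\xi)$. It sends the coefficient of $\epsilon^2$ to $-\frac a2A(\xi)$. Adding $\epsilon^2H$ to the metric changes this coefficient by $DE_{g_s^\xi+g_B}H$, which $\Pi^\xi$ annihilates by Lemma \ref{lem:product}(i).
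\end{proof}

\subsection{The inductive argument}

Neither $DE_0$ nor $J$ is surjective. The next lemma shows that the errors we meet satisfy the required compatibility conditions.

\begin{lemma}\label{lem:constraints}
Let $g=\hat g+O(\epsilon)$ be a smooth family of two-scale metrics with $E(g)=\epsilon^mf+O(\epsilon^{m+1})$. Then $\beta_0f=0$ and $(f,v)=0$.
\end{lemma}

\begin{proof}
The first equation is the leading term of $\beta_gE(g)=0$. For the second, realise $g$ on $M_N$. The metrics at phases $0$ and $1$ are isometric, so $\int_0^1\frac{d}{dt}\scS(g)\,dt=0$. Now $\partial_tg=v+O(\epsilon)$, and $v$ is trace free for $\hat g$. By \eqref{action} and the averaged form of \eqref{average}, this integral is
$$-N\big(\epsilon^m(f,v)+O(\epsilon^{m+1})\big),\qquad \epsilon=1/N.$$
Letting $N\to\infty$ gives $(f,v)=0$.
\end{proof}

The tensor $f=\Psi(0,0,0)$ satisfies $\Pi f=0$, because $A(0)=0$. It satisfies $\beta_0f=0$ by Lemma \ref{lem:constraints}. Setting $H_0=-L_0^{-1}f$, we obtain $\Psi(0,0,H_0)=0$ from Lemma \ref{lem:product}(ii). For $\zeta\in\Gamma(Q)$ put
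$$\Psi'(\zeta)=\frac{d}{d\tau}\Big|_{\tau=0}\Psi(0,\tau\zeta,H_0).$$
Differentiate the second equation of \eqref{psi} at $\xi=0$, $H=H_0$. The derivative of $\Pi^\xi$ does not contribute, since $\Psi$ vanishes there. We obtain
\begin{equation}\label{linearised}
\Pi\,\Psi'(\zeta)=-\tfrac a2J\zeta.
\end{equation}

\begin{theorem}\label{thm:approx}
For each $m\geq3$ there are polynomials $\xi(\epsilon)$ and $H(\epsilon)$, with coefficients in $\Gamma(Q)$ and in the symmetric two-scale tensors respectively, such that $\xi(0)=0$, $H(0)=H_0$, and
$$\bar g=G(\epsilon,\xi(\epsilon))+\epsilon^2H(\epsilon)$$
satisfies $E(\bar g)=O(\epsilon^m)$.
\end{theorem}

\begin{proof}
For $m=3$ take $\xi=0$ and $H=H_0$. Suppose that $m\geq3$ and $E(\bar g)=\epsilon^mf+O(\epsilon^{m+1})$.

By Lemma \ref{lem:constraints}, the section $\Pi f\in\Gamma(Q)$ is orthogonal to $v$. By Lemma \ref{lem:jacobi} there is $\zeta\in\Gamma(Q)$ with $\frac a2J\zeta=\Pi f$. Replace $\xi(\epsilon)$ by $\xi(\epsilon)+\epsilon^{m-2}\zeta$. Since $m\geq3$, Taylor's theorem shows that $\Psi$ changes by $\epsilon^{m-2}\Psi'(\zeta)+O(\epsilon^{m-1})$. The new error is thus $\epsilon^mf'+O(\epsilon^{m+1})$, where $f'=f+\Psi'(\zeta)$.

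We have $\Pi f'=0$ by \eqref{linearised}, and $\beta_0f'=0$ by Lemma \ref{lem:constraints} applied to the new metric. Now replace $H(\epsilon)$ by $H(\epsilon)-\epsilon^{m-2}L_0^{-1}f'$. By \eqref{psi} and Lemma \ref{lem:product}(ii), this cancels $\epsilon^mf'$ and leaves an error $O(\epsilon^{m+1})$.
\end{proof}

\subsection{The linearisation}

For the rest of the paper, $\bar g$ is the metric of Theorem \ref{thm:approx} with $m=6$, and $L=L_{\bar g}$. We now show that $L$ acts on suitable extensions of sections of $Q$ as a multiple of the Jacobi operator.

\begin{proposition}\label{prop:test}
For each $\zeta\in\Gamma(Q)$ there is a family of symmetric two-scale tensors $\eta_\zeta=\zeta+O(\epsilon)$ such that
$$L\eta_\zeta=-\tfrac a2\epsilon^2J\zeta+O(\epsilon^3).$$
\end{proposition}

\begin{proof}
Let $\eta=\frac{d}{d\tau}\big|_{\tau=0}G(\epsilon,\xi(\epsilon)+\tau\zeta)=\zeta+O(\epsilon)$. Lemma \ref{lem:psi} gives
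$$DE_{\bar g}\eta=\epsilon^2\Psi'(\zeta)+O(\epsilon^3).$$
Since $\beta_0\zeta=0$, we have $\beta_{\bar g}\eta=O(\epsilon)$. At $\epsilon=0$ the operator $\beta_{\bar g}\delta_{\bar g}^*$ is $\frac12(\nabla^*\nabla+1)$, which is invertible on $\Sigma\times B$ for each $s$. Inverting it twice, we find a two-scale one-form $Z=\epsilon Z_1+\epsilon^2Z_2$ such that $\eta'=\eta-\delta_{\bar g}^*Z$ satisfies $\beta_{\bar g}\eta'=O(\epsilon^3)$.

Moreover $DE_{\bar g}(\delta^*_{\bar g}Z)=\frac12\Lie_{Z^\sharp}E(\bar g)=O(\epsilon^6)$. Hence \eqref{identities} gives $L\eta'=\epsilon^2\Psi'(\zeta)+O(\epsilon^3)$. By \eqref{linearised}, the tensor
$$\eta_\zeta=\eta'-\epsilon^2L_0^{-1}(1-\Pi)\Psi'(\zeta)$$
has the required properties.
\end{proof}

\section{Solving the Einstein equation}\label{sec:solve}

We now work on $M_N$, with $\epsilon=1/N$ small and $t\in[0,1]$. In this section $\langle\cdot,\cdot\rangle_{L^2}$ and $\|\cdot\|$ denote the $L^2$ inner product and norm of $\bar g$. All the metrics which occur are uniformly equivalent, together with their derivatives.

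\subsection{A bound for the inverse}

We first show that tensors on which $L$ is small are close to the fibrewise kernel and vary slowly along the base.

Put $\check g=g_s^{\xi(\epsilon)}+g_B$. Since $X^{\xi(\epsilon)}=O(\epsilon)$, the definition \eqref{defG} shows that $\bar g=\check g+O(\epsilon^2)$. The spaces $Q(g_s^{\xi(\epsilon)})$ form a complex vector bundle over the product of an interval and $\R/\Z$, and such a bundle is trivial. Choose a smooth real orthonormal frame $e_1,\dots,e_k$ for it. For a symmetric two-tensor $h$ on $M_N$, define
$$f_j=\int_{\mathrm{fibre}}\langle h,e_j\rangle_{\check g}\,dv,\qquad p=\sum_jf_je_j,\qquad r=h-p.$$
Thus $f=(f_1,\dots,f_k)$ is a function on $B_N$, and $p$ is the fibrewise projection of $h$ to the kernel.

\begin{lemma}\label{lem:coercive}
For $N\gg0$ we have
$$\|r\|^2+\int_{B_N}|df|^2\leq C\big(|\langle Lh,h\rangle_{L^2}|+\epsilon^2\|h\|^2\big).$$
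\end{lemma}

\begin{proof}
Let $\mathcal I(h)=\int|\nabla h|^2-2\langle\Ro h,h\rangle$, computed with $\check g$. By \eqref{defL},
\begin{equation}\label{compare}
\big|2\langle Lh,h\rangle_{L^2}-\mathcal I(h)\big|\leq C\epsilon^2\|h\|_{H^1}^2.
\end{equation}
Write the Levi-Civita connection of $\check g$ as $\nabla^0+S$, where $\nabla^0$ preserves the vertical and horizontal subbundles and $S$ exchanges them. The Christoffel symbols in the proof of Proposition \ref{prop:ricci} show that $S=O(\epsilon)$, and that $S$ occurs only in vertical derivatives. Write $\nabla^0_V$ and $\nabla^0_H$ for the vertical and horizontal derivatives.

Let $R^0$ be the sum of the intrinsic curvature tensors of the fibre and of the base. Then $R-R^0=O(\epsilon)$. By the Gauss equation, its purely vertical component is $O(\epsilon^2)$. Define $\mathcal I^0$ like $\mathcal I$, using $\nabla^0$ and $R^0$, and set
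$$D^2=\|r\|^2+\|\nabla_V^0r\|^2+\|\nabla^0_Hh\|^2.$$

The tensor $p$ is vertical and $Sp$ is mixed, so $\langle\nabla^0p,Sp\rangle=0$. Also $\|\nabla_V^0p\|\leq C\|p\|$, since $p$ lies in a finite-dimensional space on each fibre. Every term of order $\epsilon$ in $\mathcal I-\mathcal I^0$ therefore contains a factor $r$ or $\nabla^0_Vr$. Hence
\begin{equation}\label{compare2}
|\mathcal I(h)-\mathcal I^0(h)|\leq C\epsilon D\|h\|+C\epsilon^2\|h\|^2,\qquad \|h\|_{H^1}\leq C(D+\|h\|).
\end{equation}

We claim that $\mathcal I^0(h)\geq C^{-1}D^2$. Both sides split over the three blocks of $h$, so we treat the blocks in turn.

On the vertical block, $\mathcal I^0$ is $\|\nabla^0_Hh\|^2$ plus the integral over $B_N$ of the quadratic form of $\nabla^*\nabla-2\Ro$ on the fibres. This operator is non-negative with kernel spanned by the $e_j$. Its form therefore controls the fibrewise $H^1$-norm of $r$, uniformly over our compact family of hyperbolic metrics.

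On the mixed block, $\mathcal I^0(h)=\|\nabla^0h\|^2$. Here $\|h\|\leq C\|\nabla_V^0h\|$, because the fibres have no non-zero parallel one-forms.

On the horizontal block, $\mathcal I^0(h)=\|\nabla_V^0h\|^2+\mathcal I_B(h)$, where
$$\mathcal I_B(h)=\int|\nabla^0_Hh|^2-2\langle\Ro^Bh,h\rangle.$$
Apply \eqref{koiso} along the leaves $\{x\}\times\hat B$ and integrate over $M_N$. The horizontal derivative of the fibre area form is $O(\epsilon)$, so the divergence term contributes at most $C\epsilon\|h\|\|\nabla^0_Hh\|$. Thus
$$\mathcal I_B(h)\geq C^{-1}\|h\|^2-C\epsilon\|h\|\|\nabla^0_Hh\|.$$
Adding a small fixed multiple of the trivial bound $\mathcal I_B(h)\geq\|\nabla^0_Hh\|^2-C\|h\|^2$ gives $\mathcal I_B(h)\geq C^{-1}(\|h\|^2+\|\nabla^0_Hh\|^2)$ for small $\epsilon$. This proves the claim.

Combining the claim with \eqref{compare} and \eqref{compare2}, and absorbing terms, we get
$$D^2\leq C\big(|\langle Lh,h\rangle_{L^2}|+\epsilon^2\|h\|^2\big).$$
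Finally, the horizontal derivatives of the $e_j$ and of the fibre area form are $O(\epsilon)$. Hence $\int_{B_N}|df|^2\leq C(\|\nabla^0_Hh\|^2+\epsilon^2\|h\|^2)$.
\end{proof}

\begin{proposition}\label{prop:inverse}
For $N\gg0$, every $\lambda\in\R$ and every $h\in H^2$ with $\langle h,v\rangle_{L^2}=0$, we have
$$\|h\|\leq CN^2\,\|Lh+\lambda v\|.$$
\end{proposition}

\begin{proof}
Write $\langle\cdot,\cdot\rangle_N=N^{-1}\langle\cdot,\cdot\rangle_{L^2}$. If the estimate fails, there is a sequence $N\to\infty$, with phases $t_N$, tensors $h_N$ and numbers $\lambda_N$, such that
$$\|h_N\|_N=1,\qquad \langle h_N,v\rangle_N=0,\qquad \|Lh_N+\lambda_Nv\|_N=o(\epsilon^2).$$
Then $\langle Lh_N,h_N\rangle_N=o(\epsilon^2)$. For the corresponding $r_N$ and $f_N$, Lemma \ref{lem:coercive} gives
$$\|r_N\|_N\leq C\epsilon,\qquad \int_{B_N}|df_N|^2\leq C\epsilon.$$

We extract a limit on the circle. Choose a connected, relatively compact domain $\Omega\subset\hat B$ with smooth boundary, which meets $\sigma\Omega$ and whose translates cover $\hat B$. For $j\in\Z/N$, let $f^j_N$ be the mean of $f_N$ on $\sigma^j\Omega$. The Poincar\'e inequality on $\Omega$ gives
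$$\sum_j\int_{\sigma^j\Omega}|f_N-f_N^j|^2+\sum_j|f_N^{j+1}-f_N^j|^2\leq C\int_{B_N}|df_N|^2\leq C\epsilon.$$
Let $F_N:\R/\Z\to\R^k$ be piecewise linear, with $F_N(t_N+j/N)=f_N^j$. On $\sigma^j\Omega$ we have $u=t_N+j/N+O(\epsilon)$. The last inequality and the normalisation of $h_N$ therefore give
$$\|F_N\|_{H^1(\R/\Z)}\leq C,\qquad \frac1N\int_{B_N}|f_N-F_N\circ u|^2\leq C\epsilon^2.$$
A subsequence of $F_N$ converges uniformly. Using the frame $e_j$ at $\epsilon=0$, its limit defines a continuous section $\zeta_\infty$ of $Q$, and $\|h_N-\zeta_\infty\|_N\to0$. By \eqref{average},
$$(\zeta_\infty,\zeta_\infty)=1,\qquad(\zeta_\infty,v)=0.$$

Now pair $Lh_N+\lambda_Nv$ with the tensor $\eta_\zeta$ of Proposition \ref{prop:test}, and divide by $\epsilon^2$. As $L$ is self-adjoint, we find for every $\zeta\in\Gamma(Q)$ that
$$-\tfrac a2(\zeta_\infty,J\zeta)+\epsilon^{-2}\lambda_N\big((v,\zeta)+o(1)\big)=o(1).$$
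The choice $\zeta=v$ shows that $\epsilon^{-2}\lambda_N\to0$. Hence $(\zeta_\infty,J\zeta)=0$ for all $\zeta$. So $\zeta_\infty$ is orthogonal both to $v$ and to the image of $J$. By Lemma \ref{lem:jacobi} it vanishes, which is a contradiction.
\end{proof}

\subsection{The equation with one free parameter}

Fix an integer $l>d/2+2$, and let $\kappa=v/\|v\|$. Since $\|v\|$ is comparable to $N^{1/2}$, both $\kappa$ and $\partial_t\kappa$ are bounded in $H^{l+2}$. By bounded geometry, the constants in the Sobolev embedding, multiplication and elliptic estimates on $M_N$ are independent of $N$.

The operator
$$P(h,\lambda)=\big(Lh+\lambda\kappa,\ \langle h,\kappa\rangle_{L^2}\big),\qquad P:H^{l+2}\times\R\to H^l\times\R,$$
is Fredholm of index zero. It is injective by Proposition \ref{prop:inverse}, and hence invertible. We claim that
\begin{equation}\label{Pbound}
\|P^{-1}\|\leq CN^2.
\end{equation}
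Indeed, suppose $P(h,\lambda)=(y,\mu)$. Applying Proposition \ref{prop:inverse} to $h-\mu\kappa$ gives $\|h\|\leq CN^2(\|y\|+|\mu|)$. The same bound holds for $\lambda=\langle y,\kappa\rangle_{L^2}-\langle h,L\kappa\rangle_{L^2}$. The elliptic estimate $\|h\|_{H^{l+2}}\leq C(\|Lh\|_{H^l}+\|h\|)$ then gives \eqref{Pbound}.

We impose the Bianchi gauge, as in \cite{biquard,anderson}, and consider the system
\begin{equation}\label{system}
E(\bar g+h)+\delta^*_{\bar g+h}\beta_{\bar g}h+\lambda\kappa=0,\qquad\langle h,\kappa\rangle_{L^2}=0.
\end{equation}

\begin{proposition}\label{prop:family}
For $N\gg0$, the system \eqref{system} has a solution $(h_t,\lambda_t)$ depending smoothly on $t\in[0,1]$, such that $h_1=\phi^*h_0$ and
$$\|h_t\|_{H^{l+2}}+|\lambda_t|\leq CN^{-7/2},\qquad\|\partial_th_t\|_{H^{l+2}}\leq CN^{-3/2}.$$
\end{proposition}

\begin{proof}
By \eqref{identities}, the system has the form
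$$P(h,\lambda)=-\big(E(\bar g)+\mathcal N(h),\,0\big).$$
The remainder $\mathcal N$ is a second order operator, with uniformly bounded coefficients, which vanishes to second order at $h=0$. Thus, on a ball of fixed small radius,
$$\|\mathcal N(h)-\mathcal N(h')\|_{H^l}\leq C\big(\|h\|_{H^{l+2}}+\|h'\|_{H^{l+2}}\big)\|h-h'\|_{H^{l+2}}.$$
Theorem \ref{thm:approx} and the volume bound give
$$\|E(\bar g)\|_{H^l}+\|\partial_tE(\bar g)\|_{H^l}\leq CN^{-11/2}.$$
By \eqref{Pbound}, the map $(h,\lambda)\mapsto-P^{-1}(E(\bar g)+\mathcal N(h),0)$ has Lipschitz constant $O(N^{-1})$ on the ball of radius $N^{-3}$. It moves the origin by $O(N^{-7/2})$. It therefore has a unique fixed point in this ball, and the fixed point has size $O(N^{-7/2})$.

The data of \eqref{system} at $t=1$ are the pullbacks by $\phi$ of the data at $t=0$. Uniqueness gives $h_1=\phi^*h_0$.

The linearisation of \eqref{system} at the solution is $P+O(N^{-7/2})$, so its inverse is also bounded by $CN^2$. Smoothness in $t$ follows from the implicit function theorem. The derivative of the left side of \eqref{system} in $t$, with $(h,\lambda)$ held fixed, has norm at most
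$$C\big(N^{-11/2}+\|h_t\|_{H^{l+2}}+|\lambda_t|\big)\leq CN^{-7/2}.$$
This gives the bound on $\partial_th_t$.
\end{proof}

\subsection{Choosing the phase}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the path of metrics $g=\bar g+h_t$ on $M_N$, and put $w=\beta_{\bar g}h_t$. Applying $\beta_g$ to \eqref{system} and using \eqref{identities}, we get
$$\tfrac12\big(\nabla^*\nabla-\Ric(g)\big)w=-\lambda_t\,\beta_g\kappa.$$
For $N\gg0$ we have $\Ric(g)\leq-\frac12g$. Also $|\beta_gv|+|\tr_gv|\leq C\epsilon$ pointwise, because $v_s\in Q(g_s)$ and $g$ is within $C\epsilon$ of $\hat g$ in $C^2$. Pairing the equation with $w$ gives $\|w\|_{H^1}\leq C\epsilon|\lambda_t|$. Returning to \eqref{system}, we conclude that
\begin{equation}\label{final}
\|E(g)+\lambda_t\kappa\|+\|\tr_gE(g)\|\leq C\epsilon|\lambda_t|.
\end{equation}

On the other hand $\partial_t\bar g=v+O(\epsilon)$, so Proposition \ref{prop:family} gives $\|\partial_tg-v\|\leq C\epsilon\|v\|$. Substituting this and \eqref{final} into \eqref{action} yields
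$$\Big|\frac{d}{dt}\scS(g)-\lambda_t\|v\|\Big|\leq C\epsilon|\lambda_t|\|v\|.$$
The metrics at $t=0$ and $t=1$ are isometric. By Rolle's theorem, $\scS(g)$ has a critical point $t\in(0,1)$. For $N\gg0$ the last inequality forces $\lambda_t=0$ there, and then $E(g)=0$ by \eqref{final}. The tensor $h_t$ solves the quasilinear elliptic equation in \eqref{system}, so it is smooth. We take $g_N=g$.

It remains to compute the volume. Since $g_N$ is Einstein, $\scS(g_N)=-2\Vol(g_N)$. Put $G=G(\epsilon,\xi(\epsilon))$. The difference $g_N-G$ is $O(\epsilon^2)$ in $C^2$, and $E=O(\epsilon^2)$ along the segment joining the two metrics. So \eqref{action} gives $\scS(g_N)=\scS(G)+O(N^{-3})$.

The volume of $G$ is $2\pi|\chi(\Sigma)|\Vol(B)N$, by Gauss--Bonnet on the fibres. As in Lemma \ref{lem:psi}, $G$ is locally isometric to $k_u+g_B$ for a transverse path $k_s$, whose speed is $\ell+O(\epsilon)$. The vertical block of \eqref{ricci} is $-\frac12|du|^2k\,\partial_s(k^{-1}\dot k)$, which is trace free. Thus $\tr_GE(G)=-\frac14\epsilon^2|\alpha|^2|\dot k|^2$, and
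$$\scS(G)=-2\Vol(G)-\frac{\ell^2\|\alpha\|^2_{L^2(B)}}{4N}+O(N^{-2}).$$
This proves \eqref{volume}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:five}]
The mapping torus $B$ of $\psi$ is hyperbolic \cite{otal}. Scale its metric to satisfy \eqref{einstein}, and let $\alpha$ be the harmonic form in the class of the fibration. Then $M_N$ is the mapping torus of $\phi\times\psi^N$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:new}]
Let $B$ be a closed hyperbolic manifold of dimension $n=d-2$ with $b_1(B)>0$ \cite{millson}, and take $(M_N,g_N)$ with $N\gg0$. Property (ii) is Proposition \ref{prop:top}.

We may choose $\phi$ to act trivially on $H^1(\Sigma)$ \cite{thurston}. Every class in $H^1(\Sigma,\R)$ then extends to the mapping torus of $\phi$, and hence to $M_N$. So $b_1(M_N)\geq b_1(\Sigma)$, and varying the genus gives infinitely many homotopy types.

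Finally we determine the holonomy. At every point, the curvature tensor of $g_N$ is within $C/N$ of that of $\hat g$, and hence of that of the product of a hyperbolic plane and a hyperbolic $n$-space. The curvature endomorphisms of this product span $\mathfrak{so}(2)\oplus\mathfrak{so}(n)$. Their only proper non-zero invariant subspaces are the vertical and horizontal ones.

Suppose that the restricted holonomy is reducible for arbitrarily large $N$. The summands of a parallel splitting are invariant under the curvature endomorphisms. By compactness of the Grassmannian, they are then uniformly close to the vertical and horizontal spaces. Both de Rham factors have negative sectional curvature, so $g_N$ is nonpositively curved, contradicting (ii). For the same reason $g_N$ is not locally symmetric, since a locally symmetric metric of negative Ricci curvature is nonpositively curved.

As $g_N$ is not Ricci flat, Berger's classification \cite[Chapter 10]{besse} leaves three possibilities: $SO(d)$, $U(d/2)$, and $Sp(k)Sp(1)$ with $d=4k\geq8$. In the unitary case a cover of degree at most two is K\"ahler, contradicting (ii). For $N\gg0$ the curvature operator has rank at least $1+n(n-1)/2$. When $d=4k\geq8$ this equals $8k^2-10k+4$, which exceeds $\dim Sp(k)Sp(1)=2k^2+k+3$. The restricted holonomy is therefore $SO(d)$.
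\end{proof}

\begin{thebibliography}{99}

\bibitem{agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{AM} A. Ambrosetti and A. Malchiodi, \emph{Perturbation methods and semilinear elliptic problems on $\R^n$}, Birkh\"auser, 2006.

\bibitem{anderson} M. T. Anderson, \emph{Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. \textbf{73} (2006), 219--261.

\bibitem{aubin} T. Aubin, \emph{\'Equations du type Monge--Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. \textbf{102} (1978), 63--95.

\bibitem{bamler} R. Bamler, \emph{Construction of Einstein metrics by generalized Dehn filling}, J. Eur. Math. Soc. \textbf{14} (2012), 887--909.

\bibitem{BLP} A. Bensoussan, J.-L. Lions and G. Papanicolaou, \emph{Asymptotic analysis for periodic structures}, North-Holland, 1978.

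\bibitem{besse} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{biquard} O. Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque \textbf{265} (2000).

\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{brock} J. Brock, \emph{Weil--Petersson translation distance and volumes of mapping tori}, Comm. Anal. Geom. \textbf{11} (2003), 987--999.

\bibitem{DW} G. Daskalopoulos and R. Wentworth, \emph{Classification of Weil--Petersson isometries}, Amer. J. Math. \textbf{125} (2003), 941--975.

\bibitem{DS} R. Dervan and L. M. Sektnan, \emph{Optimal symplectic connections on holomorphic submersions}, Comm. Pure Appl. Math. \textbf{74} (2021), 2132--2184.

\bibitem{fine} J. Fine, \emph{Constant scalar curvature K\"ahler metrics on fibred complex surfaces}, J. Differential Geom. \textbf{68} (2004), 397--432.

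\bibitem{FP} J. Fine and B. Premoselli, \emph{Examples of compact Einstein four-manifolds with negative curvature}, J. Amer. Math. Soc. \textbf{33} (2020), 991--1038.

\bibitem{HJ} U. Hamenst\"adt and F. J\"ackel, \emph{Negatively curved Einstein metrics on Gromov--Thurston manifolds}, preprint, 2024.

\bibitem{hong} Y.-J. Hong, \emph{Constant Hermitian scalar curvature equations on ruled manifolds}, J. Differential Geom. \textbf{53} (1999), 465--516.

\bibitem{KL} M. Kapovich and B. Leeb, \emph{Actions of discrete groups on nonpositively curved spaces}, Math. Ann. \textbf{306} (1996), 341--352.

\bibitem{koiso} N. Koiso, \emph{Non-deformability of Einstein metrics}, Osaka J. Math. \textbf{15} (1978), 419--433.

\bibitem{lott} J. Lott, \emph{On the long-time behavior of type-III Ricci flow solutions}, Math. Ann. \textbf{339} (2007), 627--666.

\bibitem{millson} J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. \textbf{104} (1976), 235--247.

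\bibitem{otal} J.-P. Otal, \emph{Le th\'eor\`eme d'hyperbolisation pour les vari\'et\'es fibr\'ees de dimension 3}, Ast\'erisque \textbf{235} (1996).

\bibitem{ozuch} T. Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

\bibitem{sampson} J. H. Sampson, \emph{Applications of harmonic maps to K\"ahler geometry}, Contemp. Math. \textbf{49} (1986), 125--134.

\bibitem{thurston} W. P. Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. \textbf{19} (1988), 417--431.

\bibitem{tromba} A. J. Tromba, \emph{Teichm\"uller theory in Riemannian geometry}, Birkh\"auser, 1992.

\bibitem{wolpert} S. Wolpert, \emph{Chern forms and the Riemann tensor for the moduli space of curves}, Invent. Math. \textbf{85} (1986), 119--145.

\bibitem{yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

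\end{thebibliography}

\end{document}
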